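\documentclass[a4paper,11pt]{article}
\usepackage[text={6.5in,9in},centering]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Ent}{Ent}

\title{Sharp phase transitions for the nonlinear stochastic heat equation
with spatially colored noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the phase diagram of the stochastic heat equation on $\R^d$ for every
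nonnegative spatial correlation $f$ that satisfies Dalang's condition. The moment
Lyapunov exponents of all orders $p\in(0,1+2/d]$, $p\ne1$, leave zero at the same
noise level $\lambda_c$. This level is positive if and only if $f$ is a weight for
Hardy's inequality, and it is determined by the Hardy constant up to a factor
$\sqrt{d/2}$. Above $\lambda_c$ the solution dies out exponentially fast. Below
$\lambda_c$ the normalized solution is bounded in $L^p$ for some $p>1$ if
$\int|\xi|^{-2}\hat f(\mathrm{d}\xi)<\infty$, and it tends to zero otherwise. These
results correct and extend the second moment criterion of Chen and Kim. They require
no decay, regularity or isotropy of $f$.
\end{abstract}

\section{Introduction}

We consider the equation
\begin{equation}\label{E:SHE}
\Big(\frac{\partial}{\partial t}-\frac\nu2\Delta\Big)u(t,x)=\rho(u(t,x))\,\dot M(t,x),
\quad t>0,\ x\in\R^d,\qquad u(0,\cdot)=\mu,
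\end{equation}
where $\nu>0$ and $\dot M$ is a centered Gaussian noise with covariance
$\delta_0(t-s)f(x-y)$. The correlation $f\ne0$ is a nonnegative, nonnegative-definite,
locally integrable function; when $d=1$ it may also be $\delta_0$. The only further
assumption on $f$ is Dalang's condition
\[
\Upsilon(\beta):=(2\pi)^{-d}\int_{\R^d}\frac{\hat f(\mathrm{d}\xi)}{\beta+|\xi|^2}<\infty
\qquad(\beta>0).
\]
We write $\Upsilon(0)=\lim_{\beta\downarrow0}\Upsilon(\beta)$. The function $\rho$ is
Lipschitz with $\rho(0)=0$, and we set
\[
l_\rho:=\inf_{z>0}\frac{|\rho(z)|}{z},\qquad L_\rho:=\sup_{z>0}\frac{|\rho(z)|}{z}.
\]
The initial measure $\mu$ is nonnegative and nonzero, and
\begin{equation}\label{E:Init}
\int_{\R^d}e^{-\beta|x|}\mu(\mathrm{d}x)<\infty\quad\text{for all }\beta>0.
\end{equation}
Let $J_0(t,x)=\E u(t,x)$ be the solution without noise. For $p>0$ the Lyapunov
exponents are
\[
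\overline m_p(x):=\limsup_{t\to\infty}\frac1t\log\E[u(t,x)^p],\qquad
\underline m_p(x):=\liminf_{t\to\infty}\frac1t\log\E[u(t,x)^p].
\]

Chen and Kim \cite[Theorem 1.3]{CK} showed that if $\Upsilon(0)<\infty$, then the second
exponent vanishes for small $L_\rho$ and is positive for large $l_\rho$. They also stated
that it is positive for all $l_\rho>0$ if $\Upsilon(0)=\infty$. For the Anderson model
$\rho(u)=\lambda u$, Huang, L\^e and Nualart \cite{HLN} found a variational formula for
the exponents of integer order $n\ge2$, and L\^e \cite{Le} used hypercontractivity to
compare real orders.

Moments of order two or more do not decide whether the solution survives. That question
belongs to the theory of directed polymers. There, \emph{weak disorder} means that the
Anderson model with $\mu(\mathrm{d}x)=\mathrm{d}x$ does not tend to zero,
\emph{strong disorder} means that it does, and \emph{very strong disorder} means that it
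does so exponentially fast.

For independent weights on $\mathbb Z^d$, Junk and Lacoin \cite{JL1,JL2} proved that
strong and very strong disorder have the same threshold. The role of the exponent
$1+2/d$ in that model was found in \cite{J1,JL3}; see also \cite{JL4}. On $\R^d$, the
existence of the phases is known for compactly supported $f$ \cite{MSZ} and for kernels
with prescribed power decay \cite{Lac,CRW}; see \cite{MT} for $f=|x|^{-2}$ and
\cite{BC} for the planar lattice. The closest work is that of Cao, Rang and Wu
\cite{CRW}, who treat bounded radial and product kernels. They show that for decay of
order $|x|^{-2}$ in $d\ge3$ the two thresholds differ. For faster decay they show that
both thresholds are positive, without proving that they agree.

We settle these questions for all $f$. The quantity that governs the exponents turns out
to be the Hardy constant
\[
\lambda_H^2:=\nu\inf\Big\{\int_{\R^d}|\nabla g|^2\ud x:\ g\in C_c^\infty(\R^d),\
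\int_{\R^d}g^2f\ud x=1\Big\}.
\]

\begin{theorem}\label{T:Phase}
There are numbers $\lambda_c(p)\in[0,\infty)$, for $p>0$ and $p\ne1$, that depend only on
$p,d,\nu,f$ and have the following properties.
\begin{enumerate}
\item[(1)] If $L_\rho\le\lambda_c(p)$, then $\underline m_p\equiv\overline m_p\equiv0$.
If $l_\rho>\lambda_c(p)$, then $\inf_x\underline m_p(x)>0$ when $p>1$, and
$\sup_x\overline m_p(x)<0$ when $p<1$.
\item[(2)] $\lambda_c(p)$ takes the same value $\lambda_c$ for all $p\le1+2/d$.
\item[(3)] $\lambda_c(2)=\lambda_H$, and
\[
\lambda_H\le\lambda_c\le\sqrt{d/2}\;\lambda_H,\qquad
\frac{\lambda_H}{\sqrt{p-1}}\le\lambda_c(p)\le\lambda_H\quad(p\ge2).
\]
\end{enumerate}
In particular, for each $p\ne1$, a phase transition of order $p$ occurs (that is,
$\lambda_c(p)>0$) if and only if $\lambda_H>0$.
\end{theorem}

\begin{remark}
If $d\ge3$ and $f(x)=(1+|x|^2)^{-1}$, then $\Upsilon(0)=\infty$ but $\lambda_H>0$
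(Example \ref{Eg:Hardy}). So the necessity of $\Upsilon(0)<\infty$ for a phase transition,
which is stated in \cite{CK} and in the arXiv version of \cite{HLN}, is false. The
vanishing of the second exponent for such kernels can already be read from \cite{CRW}.
In \cite{CK}, the induction for the lower bound on $\mathcal L_n$ uses, at times larger
than $t/2$, a Gaussian estimate that was derived for times smaller than $t/2$.
\end{remark}

The condition $\Upsilon(0)<\infty$ is instead the exact criterion for survival, and it
gives survival all the way up to $\lambda_c$.

\begin{theorem}\label{T:Sharp}
(1) Suppose that $\Upsilon(0)<\infty$. Then $\lambda_H^2\ge\nu/\Upsilon(0)$. If
$p\in(1,2]$ and $L_\rho<\lambda_c(p)$, then
\[
\sup_{t>0,\,x\in\R^d}\frac{\Norm{u(t,x)}_p}{J_0(t,x)}<\infty .
\]
In particular, this holds with $p=1+2/d$ whenever $L_\rho<\lambda_c$.

(2) Suppose that $\Upsilon(0)=\infty$ and $l_\rho>0$. Then $u(t,x)/J_0(t,x)\to0$ in
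probability as $t\to\infty$, for every $x$.
\end{theorem}

For $\rho(u)=\lambda u$, every correlation thus falls into one of three classes.
\begin{center}
\begin{tabular}{l|l|l}
 & $0<\lambda<\lambda_c$ & $\lambda>\lambda_c$\\ \hline
I.\ $\Upsilon(0)<\infty$ & weak disorder & very strong disorder\\
II.\ $\Upsilon(0)=\infty$, $\lambda_H>0$ & strong, not very strong disorder & very strong disorder\\
III.\ $\lambda_H=0$ & empty, since $\lambda_c=0$ & very strong disorder
\end{tabular}
\end{center}
The thresholds for strong and very strong disorder therefore agree exactly when $f$ is
not in class II. We know of no earlier proof of their equality for a noise of class I on
$\R^d$.

In class II, the point $\lambda=\lambda_c$ belongs to the left column. In class I, we
decide this point only under additional hypotheses. The second of them also appears in
the lattice result \cite[Theorem 2.1]{JL2}.

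\begin{theorem}\label{T:Crit}
Suppose that $\Upsilon(0)<\infty$, that $\int f(z)|x-z|^{2-d}\ud z\to0$ as
$|x|\to\infty$, and that $\lambda_c>\lambda_H$. If $\mu$ has a bounded density and
$L_\rho\le\lambda_c$, then $\sup_{t,x}\Norm{u(t,x)}_p<\infty$ for all $p<1+2/d$.
\end{theorem}

We do not know whether weak disorder holds at $\lambda_c$ for every $f$ in class I.

\medskip
The lattice proof in \cite{JL1,JL2} shows that the polymer localizes at a point and then
restarts it from there. For general $f$, localization at a point need not occur; see
Example \ref{Eg:Flat}. Our proof of Theorem \ref{T:Sharp} restarts from \emph{flat}
profiles instead. A vanishing exponent gives an $L^p$ bound for such profiles that is
uniform over all scales. After a slight decrease of $\lambda$, an analysis of the Wiener
chaos expansion turns this uniform bound into one that is summable over the scales.

Throughout, $\Norm{\cdot}_p$ is the $L^p(\Omega)$ norm, and $c$ and $C$ are positive
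constants that may change from line to line. Section \ref{S:Pre} collects the tools.
Theorems \ref{T:Phase}, \ref{T:Sharp} and \ref{T:Crit} are proved in Sections
\ref{S:Phase}, \ref{S:Sharp} and \ref{S:Crit}. The Appendix contains examples.

\section{Preliminaries and comparison}\label{S:Pre}

\subsection{Some prerequisites}

A time change replaces $(\nu,\rho)$ by $(1,\rho/\sqrt\nu)$, so we take $\nu=1$. Let
$G_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/(2t)}$, so that $J_0(t,\cdot)=G_t*\mu$. Put
\[
k(t):=(f*G_t)(0)=(2\pi)^{-d}\int e^{-t|\xi|^2/2}\hat f(\mathrm{d}\xi).
\]
The function $k$ is nonincreasing and integrable near $0$. Moreover, $f*G_t\le k(t)$ and
$\int_0^\infty k(2t)\ud t=\Upsilon(0)$. By \cite{CK,CH}, equation \eqref{E:SHE} has a
unique random field solution. It is nonnegative, and for $p\ge1$,
\begin{equation}\label{E:Mom}
\Norm{u(t,x)}_p\le C_{p,T}\,J_0(t,x)\qquad(0<t\le T),
\end{equation}
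where the constant does not depend on $\mu$.

Let $u_\lambda$ be the solution for $\rho(u)=\lambda u$. Let $\cZ_\lambda(s,y;t,x)$ be the
solution of this linear equation started from $\delta_y$ at time $s$. Then
$u_\lambda(t,x)=\int\cZ_\lambda(0,y;t,x)\mu(\mathrm{d}y)$. We often omit $\lambda$.
Denote by $\Pi_n$ the projection on the $n$th Wiener chaos, and let
$\Gamma_\alpha=\sum_n\alpha^n\Pi_n$ be the Ornstein--Uhlenbeck operator.

The $n$th chaos kernel of $\cZ(s,y;t,x)/G_{t-s}(x-y)$ is $\lambda^n$ times the $n$-point
density of the Brownian bridge from $(s,y)$ to $(t,x)$. The law of the noise is invariant
under translations, time reversal and the shears $(s,z)\mapsto(s,z+bs)$. This gives the
following standard facts (compare \cite{COTX}).
\begin{enumerate}
\item[(Z1)] $\cZ(s,y;t,x)$ depends only on the noise in $[s,t]$, and the
Chapman--Kolmogorov equation holds. Averaging over the noise in a time interval replaces
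the kernel on that interval by the heat kernel.
\item[(Z2)] The law of the field $\cZ(0,y;t,x)$ is invariant under translations and under
the exchange of $x$ and $y$. The field $A_t(x):=\cZ(0,0;t,x)/G_t(x)$ is stationary in $x$.
\item[(Z3)] $\Gamma_\alpha\cZ_\lambda=\cZ_{\alpha\lambda}$ for $\alpha\in[0,1]$.
\end{enumerate}
For a finite measure $\pi\ge0$, define
\[
\pi_t(\mathrm{d}x):=\Big(\int\cZ(0,y;t,x)\pi(\mathrm{d}y)\Big)\mathrm{d}x,\quad
Z_t^\pi:=\pi_t(\R^d),\quad Z_t:=Z_t^{\delta_0},\quad W(r,t):=Z_t^{G_r}.
\]
The total mass $Z_t^\pi$ is a continuous martingale. By (Z2), $u_\lambda(t,x)$ has the law
of $Z_t$ when $\mu$ is Lebesgue measure. Let $\chi_R$ be the uniform probability measure
on $[0,R)^d$, and let $Q^R_z=Rz+[0,R)^d$ for $z\in\mathbb Z^d$. We write $Q_z=Q_z^1$.

\begin{lemma}\label{L:Jensen}
Let $\Phi$ be convex and nondecreasing on $[0,\infty)$, with $\Phi(0)=0$.
\begin{enumerate}
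\item[(1)] $\E\Phi(Z_t^{\pi*\sigma})\le\E\Phi(Z_t^\pi)$ for every probability measure $\sigma$.
\item[(2)] $\E\Phi(Z_t^\pi)\ge\sum_z\E\Phi\big(2^{-d}\pi(Q_z^R)Z_t^{\chi_R}\big)$.
\item[(3)] For $p\ge1$ and $r>0$, we have $\Norm{Z_{r+t}}_p\le C_r\Norm{W(r,t)}_p$ and
$\Norm{W(r,t)}_p\le C_d\|Z_t^{\chi_{\sqrt r}}\|_p$. For $t\ge1$, we have
$\Norm{A_t(0)}_p\le Ct^{d/2}\Norm{Z_t}_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The variable $Z_t^{\pi*\sigma}$ is an average of variables with the law of $Z_t^\pi$.

(2) Since $\Phi$ is superadditive, we may assume that $\pi$ is carried by one cube, say
$Q_0^R$. If $\sigma$ is uniform on $[-R,R)^d$, then
$\pi*\sigma\ge2^{-d}\pi(Q_0^R)\chi_R$. Now use (1).

(3) Write $Z_{r+t}=\int\cZ(0,0;r,y)\xi(y)\ud y$, where $\xi\ge0$ depends on the noise after
time $r$. Given $\xi$, Minkowski's inequality and \eqref{E:Mom} bound the $L^p$ norm by
$C_r\int G_r\,\xi\ud y$, and this integral has the law of $W(r,t)$. The same argument
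applied to the last unit of time gives $\Norm{\cZ(0,0;t,0)}_p\le C\Norm{Z_{t-1}}_p$, which
proves the third bound. For the second bound, dominate $G_r$ by a combination of
translates of $\chi_{\sqrt r}$ whose coefficients sum to $C_d$.
\end{proof}

Next we recall some facts from Gaussian analysis. For $1<p<q$, Nelson's inequality
\cite[Chapter 5]{Jan} states that
\begin{equation}\label{E:Hyper}
\Norm{\Gamma_\alpha F}_q\le\Norm{F}_p\qquad\text{if }\alpha^2\le(p-1)/(q-1).
\end{equation}
Fix $p\in(1,2)$, and put $\Ent F:=\E F^p-(\E F)^p$ for $F\ge0$. This functional is convex
\cite{LO}. Beckner's inequality \cite{Bec} gives
$\Ent\Gamma_\alpha F\le\alpha^2\Ent F$. Taylor's formula shows that
\begin{equation}\label{E:EntPhi}
c\,\E\min(X^2,|X|^p)\le\Ent(1+X)\le C\,\E\min(X^2,|X|^p)
\quad\text{if }X\ge-1,\ \E X=0.
\end{equation}
Finally, $\Gamma_z$ is a contraction of $L^p$ for all complex $z$ in an open lens that
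depends only on $p$, lies in the unit disc and contains $(-1,1)$ \cite{Wei,Epp}.

Parts (2) and (3) of the next lemma are Gaussian versions of arguments used on the
discrete cube in \cite{Sam} and \cite{EI}, respectively.

\begin{lemma}\label{L:Gauss}
Let $p\in(1,2)$ and $\alpha\in(0,1)$. Let $F\ge0$ be in $L^2$ and depend only on the noise
in disjoint time intervals $I_1,\dots,I_n$. For $S\subset\{1,\dots,n\}$, let $F_S$ be the
conditional expectation of $F$ given the noise in $\bigcup_{i\in S}I_i$.
\begin{enumerate}
\item[(1)] $\sum_i\Ent F_{\{i\}}\le\Ent F$.
\item[(2)] $\E(\Gamma_\alpha F)^p\le\mathbf E_S\,\E F_S^p$, where the random set $S$
contains each index independently with probability $\alpha^2$.
\item[(3)] There is $\theta=\theta(p,\alpha)<1$ such that
$\Norm{\Gamma_\alpha V}_p\le\theta^N\Norm{V}_p$ for all $V\in L^2$ with
$\Pi_0V=\dots=\Pi_NV=0$.
\end{enumerate}
\end{lemma}

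\begin{proof}
(1) Put $F_i=F_{\{1,\dots,i\}}$. The difference $\E F_i^p-\E F_{i-1}^p$ is the average,
over the noise in $I_1,\dots,I_{i-1}$, of $\Ent F_i$ computed with respect to the noise
in $I_i$. By convexity it is at least $\Ent F_{\{i\}}$. Sum over $i$.

(2) Write $\Gamma_\alpha=\prod_i\Gamma_\alpha^{(i)}$, where $\Gamma^{(i)}_\alpha$ acts on
the noise in $I_i$. With the rest of the noise frozen, Beckner's inequality gives
\[
\E(\Gamma^{(i)}_\alpha F)^p\le\alpha^2\E F^p+(1-\alpha^2)\E(\Gamma_0^{(i)}F)^p .
\]
All these operators commute, so we can apply this for $i=1,\dots,n$ in turn.

(3) The $L^p$-valued function $z\mapsto\Gamma_zV$ is holomorphic on the lens. It is bounded
there by $\Norm{V}_p$, and it vanishes to order $N+1$ at $0$. Let $\varphi$ map the lens
conformally onto the unit disc with $\varphi(0)=0$. Schwarz's lemma gives the claim with
$\theta=|\varphi(\alpha)|$.
\end{proof}

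\subsection{Comparison with the Anderson model}

Comparisons of the following type go back to \cite{CFG}. For \eqref{E:SHE} they were proved
in \cite{CK2} under a strengthened Dalang condition. We give a direct proof that does not
need the stronger condition.

\begin{lemma}\label{L:Comp}
For $p\ge1$,
\[
\E[u_{l_\rho}(t,x)^p]\le\E[u(t,x)^p]\le\E[u_{L_\rho}(t,x)^p].
\]
For $p\in(0,1)$, both inequalities are reversed.
\end{lemma}

\begin{proof}
Up to a linear term, $y^p$ for $p>1$ and $-y^p$ for $p<1$ are mixtures of the functions
$(y-a)_+$. The three solutions have the same mean. It therefore suffices to compare
$\E\Phi$ for convex $\Phi$ such that $\Phi''$ is bounded and Lipschitz.

The identity
$G_r(y-z)G_{t-r}(x-y)=G_t(x-z)\,G_{r(t-r)/t}\big(y-z-\tfrac rt(x-z)\big)$ and the bound
$f*G_s\le k(s)$ give
\begin{equation}\label{E:Bridge}
\iint G_{t-r}(x-y)G_{t-r}(x-y')J_0(r,y)J_0(r,y')f(y-y')\ud y\ud y'
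\le J_0(t,x)^2\,k\big(\tfrac{2r(t-r)}t\big).
\end{equation}
Fix $(t,x)$ and $\lambda\in\{l_\rho,L_\rho\}$, and put $s_j=jt/n$. Let $u^j$ equal $u$ up to
time $s_j$ and solve the linear equation afterwards. Thus $u^0=u_\lambda$ and $u^n=u$ on
$(0,t]$. For $r\in[s_j,s_{j+1})$, set
\[
\psi_r(y)=\int G_{s_{j+1}-r}(y'-y)\,\cZ_\lambda(s_{j+1},y';t,x)\ud y',
\]
with $\psi_r(y)=G_{t-r}(x-y)$ if $j=n-1$. Then $\psi_r\ge0$, it depends only on the noise
after $s_{j+1}$, and $\Norm{\psi_r(y)}_8\le CG_{t-r}(x-y)$.

Condition on the noise after $s_{j+1}$. The processes $X_r=\int u(r,y)\psi_r(y)\ud y$ and
$X'_r=\int u^j(r,y)\psi_r(y)\ud y$ are martingales on $[s_j,s_{j+1}]$. They start from the
same value and end at $u^{j+1}(t,x)$ and $u^j(t,x)$, respectively. Write
\[
q_r[g]=\iint\psi_r(y)\psi_r(y')g(r,y)g(r,y')f(y-y')\ud y\ud y'.
\]
It\^o's formula gives
\[
\E\Phi(u^{j+1}(t,x))-\E\Phi(u^j(t,x))
=\frac12\int_{s_j}^{s_{j+1}}\E\big[\Phi''(X_r)q_r[\rho(u)]-\Phi''(X_r')q_r[\lambda u^j]\big]\ud r.
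\]
We have $q_r[l_\rho u]\le q_r[\rho(u)]\le q_r[L_\rho u]$ if $l_\rho>0$, because $\rho$ then
has constant sign on $(0,\infty)$. The same holds if $l_\rho=0$, because $q_r\ge0$. So
replacing $\rho(u)$ by $\lambda u$ changes the right side in the required direction. It
remains to show that, after this replacement, the sum over $j$ tends to zero.

Let $\epsilon_n^2=\int_0^{t/n}k(s)\ud s$. The processes $u$ and $u^j$ differ by stochastic
integrals over $[s_j,r]$. By Burkholder's inequality, \eqref{E:Mom} and \eqref{E:Bridge},
\[
\Norm{u(r,y)-u^j(r,y)}_8\le C\epsilon_nJ_0(r,y),\qquad\text{and hence}\qquad
\Norm{X_r-X'_r}_8\le C\epsilon_nJ_0(t,x).
\]
By H\"older's inequality and \eqref{E:Bridge}, the sum over $j$ is at most
$C_{t,x}\,\epsilon_n\int_0^tk(2r(t-r)/t)\ud r$ in absolute value. This tends to zero.
\end{proof}

\section{Lyapunov exponents: proof of Theorem \ref{T:Phase}}\label{S:Phase}

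Let $p>1$. By Lemma \ref{L:Jensen}(1) and the Markov property,
$\E Z_{t+s}^p\le\E Z_t^p\,\E Z_s^p$. Hence
\[
\gamma_p(\lambda):=\lim_{t\to\infty}\frac1t\log\E Z_t^p
=\inf_{t>0}\frac1t\log\E Z_t^p\in[0,\infty)
\]
exists. It is convex, and so continuous, in $p\in(1,\infty)$. By (Z3) it is nondecreasing in
$\lambda$. Define $\lambda_c(p):=\sup\{\lambda\ge0:\gamma_p(\lambda)=0\}$. By (Z3) and
\eqref{E:Hyper},
\begin{equation}\label{E:pq}
\sqrt{\frac{p-1}{q-1}}\;\lambda_c(p)\le\lambda_c(q)\le\lambda_c(p)\qquad(1<p<q).
\end{equation}
The variational formula \cite[Theorem 1.2]{HLN} for the second moment, written in the
relative coordinate, is
\[
\gamma_2(\lambda)=\sup\Big\{\lambda^2\int g^2f\ud x-\int|\nabla g|^2\ud x:\
g\in H^1(\R^d),\ \int g^2\ud x=1\Big\}.
\]
Thus $\lambda_c(2)=\lambda_H<\infty$, and every $\lambda_c(p)$ is finite.

The first lemma gives bounds that are uniform over all scales.

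\begin{lemma}\label{L:Flat}
Suppose that $q>1$ and $\gamma_q(\lambda)=0$.
\begin{enumerate}
\item[(1)] If $\pi=\chi_R$ and $\tau$ is a stopping time with finitely many values, then
$\E\sum_z\pi_\tau(Q_z^R)^q\le2^{dq}$.
\item[(2)] If $1<p<q$, then $\Norm{W(r,t)}_p\le C(1+t/r)^{d/2}$ for all $r,t>0$, where
$C=C(d,p,q)$.
\end{enumerate}
Moreover, $\gamma_q(\lambda_c(q))=0$ for every $q>1$.
\end{lemma}

\begin{proof}
For $\epsilon>0$, the quantity $V(\pi)=\int_0^\infty e^{-\epsilon t}\E(Z_t^\pi)^q\ud t$ is
finite. The Markov property and Lemma \ref{L:Jensen}(2) give, for $\pi=\chi_R$,
\[
V(\chi_R)\ge\E\big[e^{-\epsilon\tau}V(\pi_\tau)\big]
\ge2^{-dq}\,V(\chi_R)\,\E\Big[e^{-\epsilon\tau}\sum_z\pi_\tau(Q_z^R)^q\Big].
\]
Divide by $V(\chi_R)$ and let $\epsilon\to0$. This proves (1).

Now take $R=\sqrt r$. By (1), $\Norm{\pi_t(Q_z^R)}_q\le2^d$. Also
$\E\pi_t(Q_z^R)\le C\exp(-c|z|^2/(1+t/r))$. By interpolation, a Gaussian bound of the same
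form holds for $\Norm{\pi_t(Q_z^R)}_p$. Summing over $z$ and using Lemma
\ref{L:Jensen}(3) proves (2).

The constant in (2) does not depend on $\lambda$. By Fatou's lemma, the bound therefore
persists at $\lambda=\lambda_c(q)$. Lemma \ref{L:Jensen}(3) then gives
$\gamma_p(\lambda_c(q))=0$ for all $p<q$. Let $p\uparrow q$.
\end{proof}

The next result is the counterpart, for general $f$, of the bound $p^*\ge1+2/d$ in
\cite{J1,JL3}. Its last step is the fractional moment criterion of \cite{CV}.

\begin{proposition}\label{P:VSD}
If $\gamma_{1+2/d}(\lambda)>0$, then $\E Z_t^{1/2}\le Ce^{-ct}$.
\end{proposition}

\begin{proof}
By continuity, we can choose $1<p_1<p<1+2/d$ with $\gamma_{p_1}(\lambda)>0$. Fix
$\epsilon>0$ with $d(p-1)<2-3\epsilon$.

\emph{Step 1. A tail estimate.} Let $Y=Z_s^{\chi_1}$. We claim that for all large $s$ there
is $a\ge e^{cs}$ such that
\begin{equation}\label{E:Tail}
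\E(Y-a)_+\ge a^{1-p}.
\end{equation}
Otherwise,
\[
\E Y^{p_1}=p_1(p_1-1)\int_0^\infty a^{p_1-2}\,\E(Y-a)_+\ud a\le p_1e^{c(p_1-1)s}+C.
\]
For small $c$, this contradicts the bound $\E Y^{p_1}\ge C^{-1}e^{\gamma_{p_1}s}$, which
follows from Lemma \ref{L:Jensen}(3).

\emph{Step 2. The loss over one time interval.} Let $R$ be the largest integer with
$2^{d+1}(2R)^d\le a$. Then $R\to\infty$ as $s\to\infty$, and $s\le C\log R$. Let $\pi$ be a
probability measure on $\Lambda=[-R,R)^d$, which is a union of $(2R)^d$ unit cubes. By Lemma
\ref{L:Jensen}(2), Jensen's inequality over the cubes, and \eqref{E:Tail},
\[
\E(Z_s^\pi-2)_+\ge\sum_z\E\big(2^{-d}\pi(Q_z)Y-2\big)_+
\ge2^{-d}\,\E\big(Y-2^{d+1}(2R)^d\big)_+\ge cR^{-d(p-1)}.
\]
Since $\sqrt y\le\frac12(1+y)-c(y-2)_+$ and $\E Z_s^\pi=1$, we obtain
\begin{equation}\label{E:Loss}
\E(Z_s^\pi)^{1/2}\le1-cR^{-d(p-1)}.
\end{equation}

\emph{Step 3. Iteration.} Let $n=\lfloor R^{2-\epsilon}/s\rfloor$ and $T=ns$. Start from a
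probability measure $\pi$ on $Q_0$, and delete the mass outside $\Lambda$ at the times
$s,2s,\dots,ns$. By \eqref{E:Loss}, the square root of the remaining mass has mean at most
$(1-cR^{-d(p-1)})^n$. This is at most $e^{-R^\epsilon}$ when $s$ is large. The mean of the
deleted contribution to $Z_T^\pi$ is at most the probability that a Brownian motion started
from $\pi$ leaves $\Lambda$ before time $T\le R^{2-\epsilon}$. Hence
$\E(Z_T^\pi)^{1/2}\le Ce^{-cR^\epsilon}$.

We use this bound for the cubes in $\Lambda$, and Jensen's inequality for the other cubes.
If $s$ is large enough, then
\[
\E\sum_z\pi_T(Q_z)^{1/2}\le CR^de^{-cR^\epsilon}
+C\sum_{|z|\ge R}e^{-c|z|^2/R^{2-\epsilon}}\le\frac12 .
\]
Fix such an $s$. By subadditivity of the square root and translation invariance,
\[
\E\sum_z\pi_T(Q_z)^{1/2}\le\frac12\sum_z\pi(Q_z)^{1/2}
\]
for every finite measure $\pi$. Therefore $\E Z_{jT}^{1/2}\le2^{-j}$. The claim follows
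because $Z_t^{1/2}$ is a supermartingale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Phase}]
Set $\lambda_c:=\lambda_c(1+2/d)$, and define $\lambda_c(p):=\lambda_c$ for $p<1$. We will
use H\"older's inequality in the form
\begin{equation}\label{E:Holder}
\E X\le(\E X^\theta)^{a}(\E X^q)^{1-a},\qquad 0<\theta<1<q,\quad a=\frac{q-1}{q-\theta}.
\end{equation}

If $\lambda>\lambda_c$, then Proposition \ref{P:VSD} and \eqref{E:Holder} with $X=Z_t$ give
$\gamma_q(\lambda)>0$ for every $q>1$. Thus $\lambda_c(q)\le\lambda_c$. Together with
\eqref{E:pq}, this proves (2).

If $d\le2$, then $\lambda_H=0$, since there are test functions that equal $1$ on a given
ball and have arbitrarily small Dirichlet energy. All the thresholds then vanish by
\eqref{E:pq}. If $d\ge3$, part (3) follows from \eqref{E:pq} applied to the pairs
$(1+2/d,2)$ and $(2,p)$.

It remains to prove (1). We have $J_0(t,x)\ge c_xt^{-d/2}$ for $t\ge1$, and
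$G_t(y)\le t^{-d/2}e^{\beta^2t/2-\beta|y|}$ for every $\beta>0$. So \eqref{E:Init} gives
$t^{-1}\log J_0(t,x)\to0$.

Let $p>1$. By (Z2) and Minkowski's inequality,
\begin{equation}\label{E:uA}
\Norm{u_\lambda(t,x)}_p\le J_0(t,x)\Norm{A_t(0)}_p .
\end{equation}
For a lower bound, note that $u_\lambda(t,x)$ has the law of
$\int G_t(y-x)A_t(y-x)\mu(\mathrm{d}y)$. For $t\ge1$, this is at least
$c_xt^{-d/2}\int A_t\ud\sigma$, where $\sigma$ is a compactly supported probability measure
that does not depend on $t$. We have $G_t\le C\,G_{2t}*\sigma$ for $t\ge1$, and
$Z_t=\int G_tA_t\ud y$. So stationarity gives
$\Norm{Z_t}_p\le C\Norm{\int A_t\ud\sigma}_p$. With Lemmas \ref{L:Jensen}(3) and
\ref{L:Comp}, we conclude that
\[
\gamma_p(l_\rho)\le\underline m_p(x)\le\overline m_p(x)\le\gamma_p(L_\rho).
\]
This proves (1) for $p>1$, the endpoint being covered by Lemma \ref{L:Flat}.

Let $p<1$. Jensen's inequality gives $\overline m_p\le0$. If $L_\rho\le\lambda_c$, then
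\eqref{E:Holder} with $\theta=p$ and $q=1+2/d$ gives $\underline m_p\ge0$.

Suppose finally that $\lambda=l_\rho>\lambda_c$. Apply Lemma \ref{L:Comp}, average over the
noise in $[0,1]$, and use (Z2). Since $J_0(1,x+y)\le C_{\beta,x}e^{\beta|y|}$, we get
\begin{align*}
\E u(t+1,x)^{1/2}&\le\E\Big(\int J_0(1,x+y)\,\cZ_\lambda(0,0;t,y)\ud y\Big)^{1/2}\\
&\le Ce^{\beta t/2}\,\E Z_t^{1/2}+C\Big(\int_{|y|>t}e^{\beta|y|}G_t(y)\ud y\Big)^{1/2}.
\end{align*}
For small $\beta$, the right side decays exponentially by Proposition \ref{P:VSD}, at a rate
that does not depend on $x$. Jensen's inequality extends this to $p<1/2$, and interpolation
with the first moment extends it to $1/2<p<1$.
\end{proof}

\section{Survival and extinction: proof of Theorem \ref{T:Sharp}}\label{S:Sharp}

Until the final proof of this section, we assume that $\Upsilon(0)<\infty$ and fix
$p\in(1,2)$. Each statement below holds for \emph{every} $\lambda\in(0,\lambda_c(p))$, with
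constants that depend on $\lambda$. We may therefore apply earlier statements at a slightly
larger value of $\lambda$. By \eqref{E:pq} and Lemma \ref{L:Flat},
\begin{equation}\label{E:Flat}
\Norm{W_\lambda(r,t)}_p\le C(1+t/r)^{d/2}\qquad\text{for }\lambda<\lambda_c(p).
\end{equation}

With $x_0=0$ and $\zeta_i=\xi_i+\dots+\xi_n$, define
\begin{align*}
\kappa_n(t_1,\dots,t_n)&:=\int\prod_{i=1}^nG_{2t_i}(x_i-x_{i-1})f(x_i)\ud x_i\\
&\phantom{:}=(2\pi)^{-nd}\int\prod_{i=1}^ne^{-t_i|\zeta_i|^2}\hat f(\mathrm{d}\xi_i).
\end{align*}
Then $\kappa_1(t)=k(2t)$, and $\kappa_n$ is nonincreasing in each variable. Taking $x_0\ne0$
inserts the factor $e^{ix_0\cdot\zeta_1}$ in the last integral, so it cannot increase the
value. Hence
\begin{equation}\label{E:Sub}
\kappa_{n+m}(\mathbf t,\mathbf t')\le\kappa_n(\mathbf t)\,\kappa_m(\mathbf t').
\end{equation}
By the It\^o isometry,
\begin{equation}\label{E:Chaos}
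\Norm{\Pi_nW_\lambda(r,t)}_2^2=\lambda^{2n}\int_{t_i>0,\ t_1+\dots+t_n<t}
\kappa_n(r+t_1,t_2,\dots,t_n)\ud t_1\cdots\mathrm{d}t_n .
\end{equation}
The basic quantity is the weight of a cluster of $n$ interactions whose gaps are at most
$s$ and which is preceded by a gap $\tau$:
\[
D_n(\tau,s):=\int_{[0,s]^{n-1}}\kappa_n(\tau,t_2,\dots,t_n)\ud t_2\cdots\mathrm{d}t_n .
\]

The first lemma converts the $L^p$ bound \eqref{E:Flat} into an $L^2$ bound, even though the
second moment of the solution may grow exponentially. It uses the argument behind the
level-$n$ inequalities \cite[Section 9.5]{OD}.

\begin{lemma}\label{L:Level}
For $\lambda<\lambda_c(p)$, there are $K$ and $C$ such that
$\lambda^{2n}D_n(\tau,s)\le Cn/\tau$ whenever $n\ge1$ and $\tau\ge K^ns$.
\end{lemma}

\begin{proof}
Let $t\le r$ and $1\le i\le r/t$. The conditional expectation of $W(r,r)$ given the noise in
$[(i-1)t,it]$ has the law of $W(r+(i-1)t,t)$. By Lemma \ref{L:Jensen}(1), its entropy is at
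least $\Ent W(2r,t)$. So Lemma \ref{L:Gauss}(1) and \eqref{E:Flat} give
$\Ent W(2r,t)\le Ct/r$.

Put $X=W(2r,t)-1$. By \eqref{E:Hyper} and \eqref{E:EntPhi},
\begin{align*}
\Norm{\Pi_nX}_2&\le\Norm{X1_{|X|\le1}}_2+(p-1)^{-n/2}\Norm{X1_{|X|>1}}_p\\
&\le C(t/r)^{1/2}+C(p-1)^{-n/2}(t/r)^{1/p}.
\end{align*}
Choose $t=ns$ and $2r=\tau-s$, so that $t/r\le4nK^{-n}$ if $K\ge2$. Since $1/p>1/2$, we can
take $K$ so large that $t\le r$ and the first term dominates for all $n$. Then
\eqref{E:Chaos} and the monotonicity of $\kappa_n$ give
\[
\lambda^{2n}sD_n(\tau,s)\le\Norm{\Pi_nX}_2^2\le Cns/\tau.\qedhere
\]
\end{proof}

The bound $1/\tau$ just fails to be integrable. We improve it to the integrable function
$k$, up to a small error, by using self-adjointness.

\begin{lemma}\label{L:Spec}
For $\lambda<\lambda_c(p)$, there are $K>1$, $C$ and $\theta<1$ such that
\[
\lambda^{2n}D_n(\tau,s)\le C\theta^n\big(k(\tau/3)+\theta^N/\tau\big)
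\qquad\text{whenever }1\le n\le N,\ \tau\ge K^Ns .
\]
\end{lemma}

\begin{proof}
Let $H=\int_0^sG_{2t}\ud t$. The operator $\mathcal Ag=H*(fg)$ on $L^2(f\,\mathrm{d}x)$ is
symmetric and nonnegative. It is bounded by Schur's test, since $H*f\le\Upsilon(0)$. Put
$S_n=\langle G_\tau,\mathcal A^{n-1}G_\tau\rangle_{L^2(f)}$. For $b>0$ and $y\ge0$, we have
$(by)^{n-1}\le1+(by)^{N-1}$. So the spectral theorem gives
\begin{equation}\label{E:LogCvx}
b^{n-1}S_n\le S_1+b^{N-1}S_N .
\end{equation}

We now compare $S_n$ with $D_n$. In Fourier variables,
\begin{align*}
S_n&=(2\pi)^{-(n+1)d}\int e^{-\frac\tau2(|\eta|^2+|\eta+\zeta_1|^2)}
\prod_{i=2}^n\hat H(\eta+\zeta_i)\ud\eta\prod_{i=1}^n\hat f(\mathrm{d}\xi_i),\\
D_n(\tau,s)&=(2\pi)^{-nd}\int e^{-\tau|\zeta_1|^2}\prod_{i=2}^n\hat H(\zeta_i)
\prod_{i=1}^n\hat f(\mathrm{d}\xi_i),
\end{align*}
where $\hat H(\zeta)=\int_0^se^{-t|\zeta|^2}\ud t$. We have
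$|\nabla\log\hat H(\zeta)|\le2|\zeta|\min(s,|\zeta|^{-2})\le2\sqrt s$. If $\tau\ge N^2s$, the
ratio of the two products of $\hat H$ therefore lies between $e^{-2\sqrt\tau|\eta|}$ and
$e^{2\sqrt\tau|\eta|}$. Also,
\[
\tfrac12|\eta|^2+\tfrac13|\zeta_1|^2\le|\eta|^2+|\eta+\zeta_1|^2\le3|\eta|^2+2|\zeta_1|^2 .
\]
Integrating over $\eta$, we find that for $n\le N$,
\[
c_d\,D_n(\tau,s)\le\tau^{d/2}S_n\le C_d\,D_n(\tau/6,s).
\]

Choose $\lambda<\lambda_1<\lambda_2<\lambda_c(p)$. Let $K$ be six times the constant of Lemma
\ref{L:Level} for $\lambda_2$. Then \eqref{E:LogCvx} with $b=\lambda_1^2$ gives
\[
\lambda_1^{2n}D_n(\tau,s)\le Ck(\tau/3)+C\lambda_1^{2N}D_N(\tau/6,s)
\le Ck(\tau/3)+CN(\lambda_1/\lambda_2)^{2N}/\tau .
\]
Multiply by $(\lambda/\lambda_1)^{2n}$ to conclude.
\end{proof}

Next we remove the restriction on the gaps. For large $r$ and $\theta\in(0,1)$, put
\[
N(r):=\lfloor(\log r)^{1/3}\rfloor,\qquad e_\theta(r):=r\,k(r/3)+\theta^{N(r)}.
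\]
Since $k$ is monotone and integrable, $e_\theta$ is bounded, and it is \emph{summable along
every increasing geometric sequence}.

\begin{lemma}\label{L:Glue}
For $\lambda<\lambda_c(p)$, there are $C$, $r_0$ and $\theta<1$ such that
\[
\sum_{n=1}^{N(r)}\Norm{\Pi_nW_\lambda(r,t)}_2^2\le C\,\frac tr\,e_\theta(r)
\qquad(r\ge r_0,\ t\le r^2).
\]
\end{lemma}

\begin{proof}
Take $K$ and $\theta$ from Lemma \ref{L:Spec}. Write $N=N(r)$ and $s_j=\sqrt r\,K^{jN}$. For
large $r$, we have $s_N\le r$.

Let $n\le N$. In \eqref{E:Chaos}, at least one of the $n$ intervals $(s_{j-1},s_j]$,
$1\le j\le n$, contains none of the $n-1$ gaps $t_2,\dots,t_n$. For such a $j$, cut the
sequence before each gap that exceeds $s_j$, and apply \eqref{E:Sub}. This bounds the
integral in \eqref{E:Chaos} by
\[
\sum_{j=1}^n\ \sum_{m\ge1}\ \sum_{\substack{n_1+\dots+n_m=n\\ n_i\ge1}}\
\int_r^{r+t}D_{n_1}(\tau,s_{j-1})\ud\tau\ \prod_{i=2}^m\int_{s_j}^{r^2}D_{n_i}(\tau,s_{j-1})\ud\tau .
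\]
In every factor, $\tau\ge s_j=K^Ns_{j-1}$, so Lemma \ref{L:Spec} applies. Put
\[
\delta_r:=C\int_{\sqrt r}^{r^2}\big(k(\tau/3)+\theta^N/\tau\big)\ud\tau .
\]
Then $\delta_r\to0$, because $k$ is integrable and $\theta^{N(r)}\log r\to0$. There are
$\binom{n-1}{m-1}$ compositions of $n$ into $m$ parts, so
\[
\Norm{\Pi_nW_\lambda(r,t)}_2^2\le Cn\,\theta^n(1+\delta_r)^{n-1}\,\frac tr\,e_\theta(r).
\]
For large $r$, the sum over $n$ of $n\theta^n(1+\delta_r)^{n-1}$ is bounded.
\end{proof}

\begin{lemma}\label{L:Scale}
For $\lambda<\lambda_c(p)$, there are $C$, $r_0$ and $\theta<1$ such that
\[
\Ent W_\lambda(r,t)\le C(1+t/r)^{d+1}e_\theta(r)\qquad(r\ge r_0,\ t>0).
\]
\end{lemma}

\begin{proof}
If $t>r^2$, then \eqref{E:Flat} gives the bound $C(1+t/r)^d\le C(1+t/r)^{d+1}/r$. This is
enough, because $1/r\le C\theta^{N(r)}$.

Let $t\le r^2$. Choose $\lambda_1\in(\lambda,\lambda_c(p))$, and put $\alpha=\lambda/\lambda_1$.
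Write $W_{\lambda_1}(r,t)=1+F+V$, where $F$ is the sum of the chaoses of orders
$1,\dots,N(r)$. Lemma \ref{L:Glue} gives $\Norm{F}_2^2\le C(t/r)e_\theta(r)$. Together with
\eqref{E:Flat}, this gives $\Norm{V}_p\le C(1+t/r)^{d/2}$. Now
$W_\lambda(r,t)-1=\Gamma_\alpha F+\Gamma_\alpha V$. By \eqref{E:EntPhi} and Lemma
\ref{L:Gauss}(3), after increasing $\theta$ if necessary,
\[
\Ent W_\lambda(r,t)\le C\Norm{\Gamma_\alpha F}_2^2+C\Norm{\Gamma_\alpha V}_p^p
\le C(t/r)\,e_\theta(r)+C\theta^{N(r)}(1+t/r)^d.\qedhere
\]
\end{proof}

It remains to combine the scales. For the lattice model, a bound like the second one below
is due to Junk \cite{J2}.

\begin{proposition}\label{P:Bdd}
If $\lambda<\lambda_c(p)$, then $\sup_t\Norm{Z_t}_p<\infty$ and
$\sup_t\Norm{A_t(0)}_p<\infty$.
\end{proposition}

\begin{proof}
Choose $\lambda_1\in(\lambda,\lambda_c(p))$, and put $\alpha=\lambda/\lambda_1$. Fix $b>1$
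with $\alpha^2b^{d+1}<1$. Let $I_i=[b^i,b^{i+1})$ and $r_i=b^i-b^{i-1}$. Fix $i_0$ so large
that Lemma \ref{L:Scale}, at $\lambda_1$, applies to $r_{i_0}$.

Let $F$ be the conditional expectation of $Z_{b^n}$, taken at $\lambda_1$, given the noise in
$I_{i_0},\dots,I_{n-1}$. Then $\Gamma_\alpha F$ has the law of
$W_\lambda(b^{i_0},b^n-b^{i_0})$. We apply Lemma \ref{L:Gauss}(2).

Decompose $S$ into maximal runs $\{i,\dots,i+m-1\}$ of consecutive indices. In $F_S$, each
run is preceded by a period of length at least $r_i$ without noise. So the measure at time
$b^i$ has the form $\sigma*G_{r_i}$, where $\sigma$ is independent of the noise in the run. By
Lemma \ref{L:Jensen}(1), the run multiplies the $p$th moment of the total mass by at most
$1+\beta_{i,m}$, where
\[
\beta_{i,m}:=\Ent W_{\lambda_1}(r_i,b^{i+m}-b^i)\le Cb^{m(d+1)}e_\theta(r_i).
\]
A given family of disjoint runs, of lengths $m_1,m_2,\dots$, is contained in $S$ with
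probability $\prod_j\alpha^{2m_j}$. Expanding the product over the runs, we obtain
\[
\E(\Gamma_\alpha F)^p\le\mathbf E_S\prod_{\text{runs}}(1+\beta_{i,m})
\le\exp\Big(\sum_{i\ge i_0}\sum_{m\ge1}\alpha^{2m}\beta_{i,m}\Big)<\infty .
\]
This bound does not depend on $n$. With Lemma \ref{L:Jensen}(3), it proves the first claim for
every $\lambda<\lambda_c(p)$, and in particular for $\lambda_1$.

For the second claim, \eqref{E:Mom} allows us to assume that $t\ge2$. Let $F=A_t(0)$, taken at
$\lambda_1$, and let $n=\lceil\log_bt\rceil$. Use the intervals $I_i=[tb^{-i-1},tb^{-i})$ for
$0\le i<n$, together with $I_n=[0,tb^{-n})$.

Averaging over the noise in $I_i$, for $i<n$, inserts a heat kernel that is at most
$Cb^{id/2}G_t(0)$. By (Z1) and (Z2), the result is at most $Cb^{id/2}$ times a product of two
independent variables, each distributed as some $Z_s$. Hence $\E F_S^p\le Cb^{idp/2}$ if
$i\notin S$. For every $S$, Lemma \ref{L:Jensen}(3) gives $\E F_S^p\le\E F^p\le Cb^{ndp/2}$.
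The set $S$ contains $0,\dots,i-1$ with probability $\alpha^{2i}$. Splitting according to the
first missing index gives
\[
\E(\Gamma_\alpha F)^p\le C\sum_{i\ge0}\alpha^{2i}b^{idp/2}<\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Sharp}]
(1) By \eqref{E:Sub} and \eqref{E:Chaos} with $r=0$, we have
$\E Z_t^2\le\sum_n(\lambda^2\Upsilon(0))^n$. So $\lambda_H^2\ge1/\Upsilon(0)$, and in
particular $d\ge3$. For $p<2$, the moment bound follows from Lemma \ref{L:Comp},
\eqref{E:uA} and Proposition \ref{P:Bdd}. If $p=2$ and $L_\rho<\lambda_c(2)$, choose $p_1<2$
such that $L_\rho/\sqrt{p_1-1}<\lambda_c(2)\le\lambda_c(p_1)$. Then \eqref{E:Hyper} reduces the
claim to the case of $p_1$.

(2) Let $\lambda=l_\rho$. We first show that $\E Z_T^{1/2}\to0$, by a Gaussian change of
measure as in \cite{Lac}. Put $X=\int_1^T\!\int G_s(y)M(\mathrm{d}s,\mathrm{d}y)$. Its variance
is $v=\int_1^Tk(2s)\ud s$, which tends to infinity with $T$. Let $B$ be a Brownian motion, with
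expectation $\mathbf E$. The Cameron--Martin formula gives
\[
\E[Z_Te^{-aX}]=e^{a^2v/2}\,\mathbf Ee^{-a\lambda\Xi},\qquad
\Xi:=\int_1^T(f*G_s)(B_s)\ud s .
\]
By the Cauchy--Schwarz inequality,
$\E Z_T^{1/2}\le e^{a^2v/2}(\mathbf Ee^{-a\lambda\Xi})^{1/2}$.

Since $G_s(y-z)\ge2^{-d/2}e^{-|y|^2/s}G_{s/2}(z)$, we have
$(f*G_s)(y)\ge2^{-d/2}e^{-|y|^2/s}k(2s)$. Jensen's inequality then gives
\[
\Xi\ge2^{-d/2}v\,\exp\Big(-\frac1v\int_1^Tk(2s)\frac{|B_s|^2}s\ud s\Big).
\]
The expression inside the exponential has mean $-d$. With $a=v^{-3/4}$, it follows that
$a^2v\to0$ and $a\Xi\to\infty$ in probability. Thus $\E Z_T^{1/2}\to0$.

Now fix $T$ and $x$. By Lemma \ref{L:Comp}, and by averaging over the noise before time $t-T$,
\[
\E\Big(\frac{u(t,x)}{J_0(t,x)}\Big)^{1/2}
\le\E\Big(\int g_t(y)\frac{\cZ(t-T,y;t,x)}{G_T(x-y)}\ud y\Big)^{1/2},\qquad
g_t(y):=\frac{G_T(x-y)J_0(t-T,y)}{J_0(t,x)}.
\]
Let $Y_t$ have the law $G_t(x-z)\mu(\mathrm{d}z)/J_0(t,x)$. Then $g_t$ is the density of a
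Gaussian vector with random mean $x+(Y_t-x)T/t$ and covariance $T(1-T/t)I$. By
\eqref{E:Init}, for $t\ge1$,
\[
\mathbf P(|Y_t-x|>\epsilon t)\le C_xe^{-\epsilon^2t/4}\int e^{-\epsilon|z-x|/4}\mu(\mathrm{d}z)\to0 .
\]
So $g_t\to G_T(x-\cdot)$ in $L^1(\R^d)$. Consequently,
$\limsup_t\E(u(t,x)/J_0(t,x))^{1/2}\le\E Z_T^{1/2}$. Let $T\to\infty$.
\end{proof}

\section{The critical point: proof of Theorem \ref{T:Crit}}\label{S:Crit}

Let $Ug=\int_0^\infty G_{2t}*g\ud t=c_d|\cdot|^{2-d}*g$. By assumption, $Uf$ is bounded and
vanishes at infinity. For a bounded function $h$, write
$\langle h\rangle_t=\iint h(x-y)\pi_t(\mathrm{d}x)\pi_t(\mathrm{d}y)$. The use of such a
quadratic functional beyond the $L^2$ threshold follows \cite{JL1,JL2}.

\begin{lemma}\label{L:Super}
If $\lambda>\lambda_H$, there is a bounded function $h$ such that $h(x)\to1$ as $|x|\to\infty$
and $\langle h\rangle_t$ is a supermartingale.
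\end{lemma}

\begin{proof}
Choose $g\in C_c^\infty$ with $\lambda^2\int g^2f>\int|\nabla g|^2$. Let $B$ be a ball that
contains the support of $g$ and outside which $2\lambda^2Uf\le1$. Consider the operator
$\mathcal K\phi=1_BU(f\phi)$ on $L^2(B,f\,\mathrm{d}x)$. Since
\[
\Big(\int g^2f\Big)^2=\Big(\int\nabla g\cdot\nabla U(fg)\Big)^2
\le\langle g,\mathcal Kg\rangle\int|\nabla g|^2,
\]
its norm $\beta$ exceeds $\lambda^{-2}$.

Split the time integral that defines $U$ at a small time $\epsilon$. The first part of
$\mathcal K$ has norm at most $\int_0^\epsilon k(2t)\ud t$ on both $L^2$ and $L^\infty$. The
second part has a bounded kernel. So $\mathcal K$ is compact, and it has an eigenfunction
$\phi\ge0$ with eigenvalue $\beta$. A Neumann series for the first part shows that $\phi$ is
bounded. The version $\phi=\beta^{-1}1_BU(f\phi)$ is bounded below on $B$ by a positive
constant.

Put $\psi=2\lambda^2-a\phi$ and $h=1+U(f\psi)$. Outside $B$, we have $h\le2$, so
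$\lambda^2h\le\psi$. In $B$, we have $\lambda^2h-\psi\le C-a(\lambda^2\beta-1)\phi\le0$ if $a$ is
large.

Let $w_t$ be the mean of the image of $\pi_t\otimes\pi_t$ under $(x,y)\mapsto x-y$. The It\^o
isometry gives $w_t=G_{2t}*w_0+\lambda^2\int_0^tG_{2(t-s)}*(fw_s)\ud s$. Also
$G_{2t}*h=h-\int_0^tG_{2s}*(f\psi)\ud s$. Combining these two identities, we get
\[
\E\langle h\rangle_t-\langle h\rangle_0=\int_0^t\!\int f\,(\lambda^2h-\psi)\ud w_s\ud s\le0
\]
for every finite initial measure. The Markov property completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Crit}]
Take $\lambda=\lambda_c$, $q=1+2/d<2$ and $\pi=\chi_1$. Write $Y_t=Z_t^\pi$ and
$Y_t^*=\max_z\pi_t(Q_z)\le Y_t$. Since $h\ge1/2$ outside a ball,
\[
\langle h\rangle_t\ge\tfrac12Y_t^2-CY_tY_t^*\ge\tfrac14Y_t^2-C(Y_t^*)^2 .
\]
Fix $a>1$ and $T>0$. Let $\tau$ be the first point of a dyadic grid of $[0,T]$ at which $Y>a$,
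with $\tau=T$ if there is no such point. By Lemma \ref{L:Super}, optional stopping and Lemma
\ref{L:Flat}(1),
\[
\E Y_\tau^2\le C+C\,\E(Y_\tau^*)^2\le C+Ca^{2-q}+C\,\E\big[Y_\tau^21_{Y_\tau>2a}\big].
\]
As the mesh tends to zero, the last term vanishes, because $Y$ is a continuous
square-integrable martingale. Hence $\mathbb P(\sup_tY_t>a)\le Ca^{-q}$. By Lemma
\ref{L:Jensen}(3), $\sup_t\Norm{Z_t}_p<\infty$ for all $p<q$. Finally, Lemma \ref{L:Comp}, (Z2)
and (Z3) give $\Norm{u(t,x)}_p\le C\Norm{Z_t}_p$ for $1\le p<q$ when $\mu$ has a bounded density.
\end{proof}

\appendix
\section{Appendix: Examples}

For $d\ge3$, we use the identity $\Upsilon(0)=c_d\int f(x)|x|^{2-d}\ud x$.

\begin{example}[Inverse square decay]\label{Eg:Hardy}
Let $d\ge3$ and $f(x)=(1+|x|^2)^{-1}=\int_0^\infty e^{-s(1+|x|^2)}\ud s$. Then
$\Upsilon(0)=\infty$. Hardy's inequality gives $\lambda_H^2\ge\nu(d-2)^2/4$, and dilating the
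test functions gives equality. So $f$ is in class II, and
\[
\lambda_c(2)=\frac{\sqrt\nu\,(d-2)}2\le\lambda_c\le\sqrt{\frac{\nu d}8}\,(d-2).
\]
\end{example}

\begin{example}[Logarithmic corrections]
Let $d\ge3$ and $f(x)=\int_0^{1/e}e^{-s|x|^2}(\log\frac1s)^{-a}\ud s$. This kernel is bounded,
and it is of order $|x|^{-2}(\log|x|)^{-a}$ at infinity. It is in class I if $a>1$. It is in
class II if $0\le a\le1$, by Hardy's inequality. It is in class III if $a<0$, by dilation.
\end{example}

\begin{example}[Correlations without decay]\label{Eg:Flat}
Let $f(x)=\exp(-x_1^2-\dots-x_j^2)$ with $j<d$. The noise is constant in the last $d-j$
coordinates, so the solution cannot localize in them. This kernel is in class III if $j\le2$,
and in class I if $j\ge3$. Theorems \ref{T:Phase} and \ref{T:Sharp} also cover arbitrary sums of
such kernels and their rotations.
\end{example}

\end{document}
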